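# The NLS approximation of deep water waves for arbitrary bounded envelopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the focusing cubic Schrödinger equation that is bounded, together with sufficiently many derivatives, is the envelope of an exact solution of the two-dimensional deep-water gravity wave equations. No decay, periodicity or limit at spatial infinity is assumed. On any fixed interval of NLS time the error is $O(\varepsilon^2)$, uniformly in space, and the approximation persists up to times $c\,\varepsilon^{-2}\log(1/\varepsilon)$. We also obtain the full Lagrangian description of the surface, including the horizontal component left open in Su's justification of the Peregrine soliton.

## 1. Introduction

### 1.1 Setting

The fluid occupies $\{y<\eta(x,t)\}$ and gravity is $1$. Let $\Phi$ be the bounded harmonic function in the fluid with surface values $\psi$, and put $G(\eta)\psi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$. The velocity on the surface is $(V,B)$, where
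$$B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .$$
The water wave equations are
$$\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2. \tag{1.1}$$
Let $\mathcal H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$, and let $\Lambda=\mathcal H\partial_x=|\partial_x|$. With $U=(\eta,\psi)$ we write (1.1) as $U_t=\mathcal LU+\mathcal N(U)$, where $\mathcal LU=(\Lambda\psi,-\eta)$.

By scaling we take the carrier wave number to be $1$. Set
$$\theta=x-t,\qquad X=\varepsilon(x-t/2),\qquad \tau=\varepsilon^2t.$$
The envelope equation is
$$iA_\tau=\tfrac18A_{XX}+\tfrac12|A|^2A. \tag{1.2}$$

### 1.2 Previous results

For decaying envelopes, Totz and Wu [TW] justified (1.2) on any fixed interval of $\tau$, with error $O(\varepsilon^{3/2})$ in Sobolev norms. Ifrim and Tataru [IT] lowered the hypothesis to $A(0)\in H^3$ and proved stability under Sobolev perturbations of size $\varepsilon^{1+\delta}$. For finite depth see [DSW, D].

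Su [Su] treated $A(0)\in1+H^{s+7}(\mathbb R)$, $s\ge4$, which includes the Peregrine soliton. His error is $O(\varepsilon^{3/2})$ in $H^s(\mathbb R)+H^{s'}(\mathbb T)$, on a $\tau$-interval whose length is dictated by the proof. In Lagrangian coordinates he controls $\operatorname{Im}z_\alpha$ but not $\operatorname{Re}z_\alpha$ [Su, Remarks 1.1 and 10.1].

Chen and Su [CS] followed small periodic perturbations of a Stokes wave up to the logarithmic time at which modulational instability develops. Schneider and Thorin treated the Peregrine soliton in model equations [ST1]. They also treated Akhmediev breathers, whose period is in general incommensurate with that of the carrier, for the cubic Klein–Gordon equation [ST2]. They leave the water wave case open. For general non-decaying or quasiperiodic water waves, the available Cauchy theory is local in time [ABZ, IWZ].

### 1.3 Results

Let $|f|_n$ denote the norm of $C^n_b(\mathbb R)$. Put $J=(\Lambda+\varepsilon^4)^{1/2}$ and $\rho_{x_0}(x)=(1+i\varepsilon^4(x-x_0))^{-1}$. For a pair $w=(w_1,w_2)$ define
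$$\|w\|_{H,n}=\|w_1\|_{H^n}+\|Jw_2\|_{H^n},\qquad \|w\|_n=\sup_{x_0\in\mathbb R}\|\rho_{x_0}w\|_{H,n}.$$

**Theorem 1.** Let $k\in\mathbb N$, $0<\delta\le1$ and $K\ge1$. There are integers $m,s$, depending only on $k,\delta$, and constants $c,C,\varepsilon_0>0$, depending also on $K$, with the following property. Let
$$0<\varepsilon\le\varepsilon_0,\qquad K^{-1}\le T\le c\log(1/\varepsilon),$$
and let $A$ solve (1.2) on $\mathbb R\times[0,T]$ with $\sup_\tau|A(\tau)|_m\le K$. Then (1.1) has a solution $U$ on $I=[0,T\varepsilon^{-2}]$ such that the following hold for all $t\in I$.

**(a) Eulerian approximation.**
$$|\eta-\varepsilon\operatorname{Re}(Ae^{i\theta})|_k+|V+iB-\varepsilon Ae^{i\theta}|_k\le Ce^{CT}\varepsilon^2 .$$

**(b) Lagrangian approximation.** Define the Stokes drift $\Theta$ and the drifted packet $W$ by
$$\Theta(\alpha,t)=\varepsilon^2\int_0^t|A(\varepsilon(\alpha-t'/2),\varepsilon^2t')|^2dt',\qquad W=A(\varepsilon(\alpha-t/2),\varepsilon^2t)\,e^{i(\alpha+\Theta-t)}.$$
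The surface has a Lagrangian parametrization $z(\alpha,t)$ with $|z-\alpha-\Theta|_0\le Ce^{CT}\varepsilon$ and
$$|z_\alpha-1+\varepsilon W|_k+|z_t-\varepsilon W|_k+|z_{tt}+i\varepsilon W|_k\le Ce^{CT}\varepsilon^2 .$$

**(c) Stability.** Every $U_0'$ with $\|U_0'-U(0)\|_s\le K\varepsilon^{1+\delta}$ is the initial value of a solution $U'$ on $I$, and $\|U'-U\|_k\le Ce^{CT}\varepsilon^{1+\delta}$.

These solutions are determined by their initial data within $C(I;C_b^{k_0})$, where $k_0$ is an absolute constant.

Part (c) allows perturbations of size $\varepsilon^{1+\delta}$ in $H^s\times H^{s+1/2}(\mathbb R)$. It also allows arbitrary perturbations of size $\varepsilon^{3+\delta}$ in $C_b^{s+1}$.

**Corollary 2.** Let
$$A_P=e^{-i\tau/2}\Big(\frac{4(1-i\tau)}{1+8X^2+\tau^2}-1\Big)$$
be the Peregrine soliton. There is $c'>0$ such that, for all small $\varepsilon$, (1.1) has a solution on $|t|\le c'\varepsilon^{-2}\log(1/\varepsilon)$ with $|\eta-\varepsilon\operatorname{Re}(A_Pe^{i\theta})|_0\le\varepsilon^{3/2}$. Its amplitude $|\eta|_0$ is $(1+o(1))\varepsilon$ at both ends of this interval and $(3+o(1))\varepsilon$ at $t=0$.

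**Corollary 3.** Fix $T>0$ and a solution of (1.2) with $\sup_{[0,T]}|A(\tau)|_2<\infty$. Then (1.1) has solutions on $[0,T\varepsilon^{-2}]$ with $\sup_t|\eta-\varepsilon\operatorname{Re}(Ae^{i\theta})|_0=o(\varepsilon)$.

**What is new.**

1. No structure at spatial infinity is required. The theorem covers Akhmediev breathers of any period, which settles the case left open in [ST2]. It also covers bounded quasiperiodic and step-like solutions.
2. The time $T$ is arbitrary and may grow like $\log(1/\varepsilon)$. The whole growth and decay of the Peregrine wave is therefore captured.
3. For fixed $T$ the uniform error is $O(\varepsilon^2)$. This is optimal, because of the second harmonic.
4. Both components of $z_\alpha$ are approximated. The phase $\Theta$, which does not appear in [Su, Theorem 1.1], is necessary in Lagrangian labels: for $A=e^{-i\tau/2}$ it equals $\varepsilon^2t$.

Two features of earlier work are not superseded. Our $m$ and $s$ are large, whereas [IT, Su] have explicit low thresholds. Also, for periodic perturbations [Su, Theorem 10.1] allows size $\varepsilon^2$, which is more than (c) gives.

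**Method.** Section 3 bounds the linearized flow on the cubic time scale around any bounded background of size $\varepsilon$. Section 4 uses this bound to correct approximate solutions to exact ones. Section 5 constructs the approximate solutions.

The form of the linearized equation and its use in a Nash–Moser scheme follow Lannes [L]. Our change of variables is a truncated version of those of Creamer et al. [Cr] and Wu [W]. Cubic estimates for the linearized flow in terms of pointwise norms are due, for decaying or periodic waves, to Hunter, Ifrim and Tataru [HIT]. Their use for the NLS approximation is due to [IT].

## 2. Preliminaries

Implicit constants may depend on $K$ and on the number of derivatives, but not on $\varepsilon$ or $T$. The letter $\sigma$ denotes an absolute integer, a loss of derivatives, which we increase finitely many times. We use freely the interpolation inequalities and the tame estimates for products and compositions [H].

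Put
$$\langle\psi\rangle_n=|\psi_x|_n+\sup_{x\ne x'}\frac{|\psi(x)-\psi(x')|}{|x-x'|^{1/2}},\qquad |w|_n=|w_1|_n+\langle w_2\rangle_n+\varepsilon^2|w_2|_0 .$$
Then
$$|w|_n\lesssim\|w\|_{n+2},\qquad \|w\|_n\lesssim\varepsilon^{-4}|w|_n. \tag{2.1}$$
The second bound follows from $\|\rho_{x_0}\|_{L^2}\approx\varepsilon^{-2}$. For the first, $\|w\|_{n+2}$ controls $w_1$, $\partial_xw_2$ and $\varepsilon^2w_2$ in $H^{n+1}$ of each interval of length $\varepsilon^{-4}$. Sobolev embedding gives the sup norms. For the Hölder quotient use Cauchy–Schwarz if $|x-x'|\le\varepsilon^{-4}$, and the bound on $\varepsilon^2|w_2|_0$ otherwise.

For $h'=1+e$ with $|e|_0\le\frac12$, define
$$\mathcal G_eq(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{h'(\alpha)h'(\beta)}{(h(\alpha)-h(\beta))^2}\,(q(\alpha)-q(\beta))\,d\beta .$$
Thus $\mathcal G_0=\Lambda$ and $\mathcal G_eq=h'\cdot(\Lambda(q\circ h^{-1}))\circ h$.

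**Lemma 2.1.** Let $\bar e(\alpha,\beta)$ be the mean of $e$ between $\beta$ and $\alpha$. Then $\mathcal G_e=\Lambda+\mathcal K_e$, where
$$\mathcal K_eq(\alpha)=\frac1\pi\int\mathsf k_e(\alpha,\beta)(q(\alpha)-q(\beta))\,d\beta,\qquad \mathsf k_e=\partial_\alpha\partial_\beta\log(1+\bar e).$$
Define $\mathcal K^1_e$ in the same way from $\mathsf k^1_e=\partial_\alpha\partial_\beta\bar e$. The derivatives of order at most $n$ of $\mathsf k_e$ and $\mathsf k_e^1$ are $\lesssim|e|_{n+2}(1+|\alpha-\beta|)^{-2}$. Those of $\mathsf k_e-\mathsf k_e^1$ obey this bound with an extra factor $|e|_0$.

*Proof.* Apply $\partial_\alpha\partial_\beta\log|\cdot|$ to $h(\alpha)-h(\beta)=(\alpha-\beta)(1+\bar e)$. This gives the formula, and hence the bounds for $|\alpha-\beta|\le1$. Elsewhere use
$$\mathsf k_e=(\alpha-\beta)^{-2}\Big(\frac{(1+e(\alpha))(1+e(\beta))}{(1+\bar e)^2}-1\Big).\qquad\square$$

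**Lemma 2.2.** Let $|\eta|_3$ be small. For bounded smooth functions:

1. $|G(\eta)\psi|_n\lesssim\langle\psi\rangle_{n+2}+|\eta|_{n+3}\langle\psi\rangle_2$.
2. $d_\eta(G(\eta)\psi)\,\zeta=-G(\eta)(B\zeta)-\partial_x(V\zeta)$.
3. $G(\eta)=\mathcal G_e$ with $e=-G(\eta)\eta$.

*Proof.* (1) The harmonic function $\operatorname{Re}(2-y+i(x-x_0))^{1/2}$ is comparable in the fluid to $(1+|x-x_0|+|y|)^{1/2}$. By the maximum principle, $|\Phi-\psi(x_0)|$ is at most $C\langle\psi\rangle_0$ times this function. Now flatten the boundary near $x_0$ and apply the local Schauder estimates, in their tame form, to $\Phi-\psi(x_0)$.

(2) This is the shape derivative formula of [L]; we check that it needs no decay. Pull back the potential for $\eta+\zeta$ by $(x,y)\mapsto(x,y+\zeta(x)\chi(y))$, where $\chi\in C_c^\infty$ equals $1$ on $[-1,1]$. This perturbs the Laplacian only in a horizontal strip.

For right sides supported in that strip, the Dirichlet problem is boundedly solvable from $C_b^{0,1/2}$ to $C_b^{2,1/2}$. To see this, use a bounded concave function of $y$ as a barrier, followed by Schauder estimates. A Neumann series then gives differentiability in $\zeta$. The derivative of $\Phi$ is the bounded harmonic function with boundary values $-B\zeta$. Differentiating $(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$ gives the formula.

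(3) Let $\Upsilon$ be the bounded harmonic extension of $\eta$. Its gradient is uniformly small. A holomorphic function with imaginary part $y-\Upsilon$ has derivative uniformly close to $1$ and is real on the surface. It therefore maps the fluid conformally onto the lower half plane. By the Cauchy–Riemann equations its boundary value $h$ satisfies $h'=1-G(\eta)\eta$. Conformal invariance gives the claim. $\square$

By (2), all derivatives of $B,V,\mathcal N$ with respect to $U$ are built from $G(\eta)$, $\partial_x$, $(1+\eta_x^2)^{-1}$ and products. So for each $j$ there is $\sigma_j$ such that, for small $|U|_{\sigma_j}$,
$$|d^j\mathcal N(U)(w^1,\dots,w^j)|_n\lesssim\sum_i|w^i|_{n+\sigma_j}\prod_{l\ne i}|w^l|_{\sigma_j}+|U|_{n+\sigma_j}\prod_l|w^l|_{\sigma_j}. \tag{2.2}$$
The same holds for $B$ and $V$. The maps $\mathcal N$, $B-\Lambda\psi$ and $V-\psi_x$ vanish to second order at $U=0$.

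On $I=[0,T\varepsilon^{-2}]$ define
$$\mathcal F(U)=\big(U(0),\ U_t-\mathcal LU-\mathcal N(U)\big).$$
We measure $U$, and pairs $g=(g_0,f)$ of initial data and source, by
$$N_n(U)=\sum_{j=0}^1\sup_I\Big(\varepsilon^{-1}|\partial_t^jU|_n+\varepsilon^{-2}|\partial_t^j(U_t-\mathcal LU)|_n\Big),$$
$$D_n(g)=\varepsilon^{-1}\|g_0\|_n+\varepsilon^{-3}\sup_I\big(\|f\|_n+\|f_t\|_n\big).$$
Bounds on the highest time derivative are understood as Lipschitz bounds. If $N_{2\sigma}(U)$ and $N_{2\sigma}(U+w)$ are at most $K$, then (2.1) and (2.2) give
$$\begin{aligned}D_n(\mathcal F(U))&\lesssim\varepsilon^{-5}N_{n+\sigma}(U),\\ D_\sigma(d\mathcal F(U)w)&\lesssim\varepsilon^{-5}N_{2\sigma}(w),\\ D_\sigma\big(\mathcal F(U+w)-\mathcal F(U)-d\mathcal F(U)w\big)&\lesssim\varepsilon^{-5}N_{2\sigma}(w)^2.\end{aligned} \tag{2.3}$$

## 3. The linearized equation

The background $U$ in this section need not be a solution.

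**Proposition 3.1.** Let $N_\sigma(U)\le K$, and let $\varepsilon$ be small in terms of $K$. Whenever the right sides below are finite, $d\mathcal F(U)w=g$ has a solution $w=\Psi(U)g$ with
$$\sup_I\|w\|_n\le Ce^{CT}\big(D'_{n+\sigma}+N_{n+\sigma}(U)D'_\sigma\big),\qquad D'_n:=\|g_0\|_n+\varepsilon^{-2}\sup_I\|f\|_n, \tag{3.1}$$
$$N_n(w)+\varepsilon^{-1}\sup_I\|w\|_n\le Ce^{CT}\big(D_{n+\sigma}(g)+N_{n+\sigma}(U)D_\sigma(g)\big). \tag{3.2}$$
Here $C=C(n,K)$. Every solution with $\sup_I\|w\|_\sigma<\infty$ coincides with this one.

*Proof.* Put $M_n=1+N_n(U)$. In this proof, $u=O(\varepsilon^j)$ means $|u|_n\lesssim\varepsilon^jM_{n+\sigma}$.

**Step 1: the good unknown.** Let $\zeta=w_1$ and $\phi=w_2-Bw_1$. By Lemma 2.2(2) the equations are
$$\zeta_t+(V\zeta)_x-G(\eta)\phi=f_1,\qquad \phi_t+V\phi_x+\mathfrak a\zeta=f_2-Bf_1,$$
where $\mathfrak a=1+B_t+VB_x$. By (2.2) and the definition of $N_n$, both $\mathfrak a-1+\Lambda\eta$ and its time derivative are $O(\varepsilon^2)$.

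**Step 2: a change of variable.** Let $\mathcal H_\varepsilon=\mathcal H(1-e^{-\Lambda/\varepsilon})$. Its kernel is $\mathrm{p.v.}\,[\pi x(1+\varepsilon^2x^2)]^{-1}$, so $|\mathcal H_\varepsilon u|_n\lesssim\log(1/\varepsilon)|u|_{n+1}$. Also
$$\partial_x\mathcal H_\varepsilon=\Lambda-\Lambda e^{-\Lambda/\varepsilon},\qquad \mathcal H_\varepsilon\Lambda=-\partial_x+\partial_xe^{-\Lambda/\varepsilon}.$$
The operators $\Lambda e^{-\Lambda/\varepsilon}$ and $\partial_xe^{-\Lambda/\varepsilon}$ have norm $\lesssim\varepsilon$ on $L^\infty$.

Set $\alpha=\kappa(x,t)=x+\mathcal H_\varepsilon\eta$. Then
$$\kappa_x=1+\Lambda\eta+O(\varepsilon^2),\qquad \kappa_t=-\psi_x+e^{-\Lambda/\varepsilon}\psi_x+\mathcal H_\varepsilon O(\varepsilon^2).$$
The time derivative of the first remainder is also $O(\varepsilon^2)$. Define
$$p\circ\kappa=\zeta/\kappa_x,\qquad q\circ\kappa=\phi,\qquad b\circ\kappa=\kappa_t+V\kappa_x,\qquad a\circ\kappa=\mathfrak a\kappa_x,$$
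and $(1+e)\circ\kappa=(1-G(\eta)\eta)/\kappa_x$. By Lemma 2.2(3),
$$p_t+(bp)_\alpha-\mathcal G_eq=\tilde f_1,\qquad q_t+bq_\alpha+ap=\tilde f_2, \tag{3.3}$$
where $\tilde f$ is obtained from $f$ as $(p,q)$ is from $w$. The formulas above give
$$b=O(\varepsilon),\qquad b_\alpha,\ a-1,\ a_t=O(\varepsilon^2). \tag{3.4}$$

Let $\tilde\eta=\eta\circ\kappa^{-1}$ and $\tilde\psi=\psi\circ\kappa^{-1}$. Apply Lemma 2.1 with $h=\kappa$ and use the Hölder bound in $\langle\psi\rangle_0$. This gives $(\Lambda\tilde\psi)\circ\kappa=\Lambda\psi+O(\varepsilon^2)$, and likewise for $\eta$. Hence
$$e=-2\Lambda\tilde\eta+O(\varepsilon^2),\qquad \tilde\eta_t=\Lambda\tilde\psi+O(\varepsilon^2),\qquad \tilde\psi_{\alpha t}=-\tilde\eta_\alpha+O(\varepsilon^2). \tag{3.5}$$

The map $w\mapsto(p,q)$ satisfies $\|(p,q)\|_n\lesssim\|w\|_{n+\sigma}+M_{n+\sigma}\|w\|_\sigma$, and so does its inverse. Indeed, $\|Ju\|_{L^2}$ is preserved up to constants by bi-Lipschitz changes of variable, because
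$$\|\Lambda^{1/2}u\|_{L^2}^2=\frac1{2\pi}\iint\frac{|u(\alpha)-u(\beta)|^2}{(\alpha-\beta)^2}\,d\alpha\,d\beta. \tag{3.6}$$
Higher derivatives are handled by the chain rule. The ratio $(\rho_{x_0}\circ\kappa)/\rho_{x_0}=1+O(\varepsilon^4)$ is harmless, since
$$\varepsilon^2\|u\|_{H^{n+1/2}}\lesssim\|Ju\|_{H^n}\lesssim\|u\|_{H^{n+1/2}}. \tag{3.7}$$

**Step 3: the weight.** Fix $\rho=\rho_{x_0}$ and put $Z=(P,Q)=\rho\,(p,q)$ and $F=\rho\tilde f$. Call a term $E$ *negligible* if, uniformly in $x_0$,
$$\|E\|_{H,n}\lesssim\varepsilon^2\big(\|Z\|_{H,n}+M_{n+\sigma}\|Z\|_{H,0}\big).$$
Since $\rho'=-i\varepsilon^4\rho^2$, commuting $\rho$ with the transport terms gives negligible terms, by (3.7). Since $1/\rho$ is affine,
$$\rho\Lambda q-\Lambda Q=i\varepsilon^4\rho\,\mathcal HQ,\qquad \rho\mathcal K_eq-\mathcal K_eQ=\frac{i\varepsilon^4}\pi\rho(\alpha)\int\mathsf k_e(\alpha,\beta)(\alpha-\beta)Q(\beta)\,d\beta .$$
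The first term is negligible by (3.7). For the second, use $\|\rho\|_{L^4}\approx\varepsilon^{-1}$, $(1+|\alpha|)^{-1}\in L^{4/3}$ and Young's inequality. Its $H^n$ norm is $\lesssim\varepsilon^4M_{n+\sigma}\|Q\|_{L^2}$, so it is negligible too.

Let $\mathcal K^1=\mathcal K^1_{-2\Lambda\tilde\eta}$. We have
$$\|Q-Q(\cdot-r)\|_{L^2}\lesssim|r|^{1/2}\|\Lambda^{1/2}Q\|_{L^2}.$$
Together with Lemma 2.1 and (3.5), this shows that $(\mathcal K_e-\mathcal K^1)Q$ is negligible and that $\|\mathcal K^1Q\|_{L^2}\lesssim\varepsilon\|Z\|_{H,0}$. Thus
$$Z_t=\mathcal AZ+(\mathcal K^1Q,0)+F+E,\qquad \mathcal AZ:=\big(\Lambda Q-(bP)_\alpha,\ -aP-bQ_\alpha\big), \tag{3.8}$$
with $E$ negligible and linear in $Z$.

**Step 4: removing $\mathcal K^1$.** Write $C_u=[u,\mathcal H]$. Then
$$\|C_uv\|_{H^n}\lesssim|u|_{n+3}\|v\|_{H^{-2}}. \tag{3.9}$$
To see this, split the kernel of $\mathcal H$ by a smooth cutoff near $0$. The far part maps $H^{-2}$ to $H^n$. The commutator with the near part has a smooth kernel supported near the diagonal.

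For bounded smooth $u$ we also have
$$\mathcal HC_u=-C_u\mathcal H,\qquad C_{\Lambda u}=\mathcal HC_{u_\alpha},\qquad \mathcal K^1_{\Lambda u}=\Lambda C_u\partial_\alpha. \tag{3.10}$$
The first identity follows from $\mathcal H^2=-1$. For compactly supported $u$, Cotlar's identity reads $C_{\mathcal Hu}=\mathcal HC_u$, and an integration by parts gives $\mathcal K^1_{\Lambda u}=\partial_\alpha C_{\mathcal Hu}\partial_\alpha$. This proves the other two identities for such $u$. In general, take $u_R=\chi(\cdot/R)u$. Then $u_R$ and $\Lambda u_R$ converge boundedly and locally uniformly with their derivatives, so the identities pass to the limit.

Define
$$\mathcal TZ=-\big(\partial_\alpha C_{\tilde\eta}P,\ \ C_{\tilde\eta}Q_\alpha+C_{\tilde\psi_\alpha}P\big),\qquad \|Z\|_*=\|P\|_{H^{-2}}+\|Q_\alpha\|_{H^{-2}}.$$
By (3.9), $\|\mathcal TZ\|_{H^{n+2}\times H^{n+2}}\lesssim\varepsilon M_{n+\sigma}\|Z\|_*$. By (3.8), $\|Z_t-\mathcal LZ-F\|_*\lesssim\varepsilon\|Z\|_{H,0}$. Hence $\mathcal T(Z_t-\mathcal LZ-F)$ and $(\mathcal A-\mathcal L)\mathcal TZ$ are negligible.

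Put $\tilde Z=Z+\mathcal TZ$. By (3.5) and (3.10), up to negligible terms the two components of $\tilde Z_t-\mathcal A\tilde Z-(1+\mathcal T)F$ are
$$-2\Lambda C_{\tilde\eta}Q_\alpha-\partial_\alpha C_{\Lambda\tilde\psi}P-\partial_\alpha C_{\tilde\eta}\Lambda Q+\Lambda C_{\tilde\eta}Q_\alpha+\Lambda C_{\tilde\psi_\alpha}P$$
and
$$-C_{\Lambda\tilde\psi}Q_\alpha+C_{\tilde\eta}P_\alpha+C_{\tilde\eta_\alpha}P-C_{\tilde\psi_\alpha}\Lambda Q-\partial_\alpha C_{\tilde\eta}P .$$
Both vanish, by the Leibniz rule and the following consequences of (3.10):
$$\partial_\alpha C_{\Lambda\tilde\psi}=\Lambda C_{\tilde\psi_\alpha},\qquad \partial_\alpha C_{\tilde\eta}\Lambda=-\Lambda C_{\tilde\eta}\partial_\alpha,\qquad C_{\Lambda\tilde\psi}\partial_\alpha=-C_{\tilde\psi_\alpha}\Lambda.$$
Therefore
$$\tilde Z_t=\mathcal A\tilde Z+(1+\mathcal T)F+\text{negligible terms}. \tag{3.11}$$
Moreover $\|\tilde Z\|_{H,0}\approx\|Z\|_{H,0}$ and $\|\tilde Z-Z\|_{H,n}\lesssim\varepsilon M_{n+\sigma}\|Z\|_{H,0}$.

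**Step 5: energy estimates.** Let $\mathcal E(P,Q)=\int a|P|^2+|JQ|^2$. Along $Z_t=\mathcal AZ$,
$$\frac{d\mathcal E}{dt}=\int(a_t+ba_\alpha-ab_\alpha)|P|^2+\varepsilon^4\int\big(b_\alpha|Q|^2-2a\operatorname{Re}(P\bar Q)\big)-2\operatorname{Re}\int bQ_\alpha\Lambda\bar Q .$$
Polarize (3.6) and integrate by parts. The last term becomes the double integral (3.6) for $Q$ with the extra factor
$$b_\alpha(\alpha)+b_\alpha(\beta)-2\frac{b(\alpha)-b(\beta)}{\alpha-\beta}.$$
So (3.4) gives $|d\mathcal E/dt|\lesssim\varepsilon^2\mathcal E$.

The commutator $[\partial_\alpha^n,\mathcal A]$ involves only derivatives of $a$ and $b$. By (3.4) and interpolation,
$$\|[\partial_\alpha^n,\mathcal A]\tilde Z\|_{H,0}\lesssim\sum_{j=1}^{n+1}\big(|\partial_\alpha^ja|_1+|\partial_\alpha^jb|_1\big)\|\tilde Z\|_{H,n+1-j}\lesssim\varepsilon^2\big(\|\tilde Z\|_{H,n}+M_{n+\sigma}\|\tilde Z\|_{H,0}\big).$$
Use (3.11) and apply Gronwall's inequality, first to $\mathcal E(\tilde Z)$ and then to $\sum_{j\le n}\mathcal E(\partial_\alpha^j\tilde Z)$. With $\gamma_n=\|Z(0)\|_{H,n}+\int_I\|F\|_{H,n}\,dt$, we obtain
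$$\sup_I\|Z\|_{H,n}\le Ce^{CT}(\gamma_n+M_{n+\sigma}\gamma_0). \tag{3.12}$$

**Step 6: conclusion.** For fixed $\varepsilon$, (3.8) is a bounded perturbation of $Z_t=\mathcal AZ+F$. Adding a viscosity $\nu Z_{\alpha\alpha}$, using the energies of Step 5 and letting $\nu\to0$ gives a solution. The same energy gives uniqueness.

The ratio of any two weights is bounded with all its derivatives. By uniqueness, $(p,q)=Z/\rho_{x_0}$ is therefore independent of $x_0$. Taking the supremum over $x_0$ in (3.12) shows that $(p,q)$ is bounded and proves (3.1).

Finally, (3.2) follows from (3.1), (2.1) and (2.2), using the equation $w_t-\mathcal Lw=d\mathcal N(U)w+f$ and its time derivative. $\square$

## 4. From approximate to exact solutions

**Theorem 4.1.** Given $k$ and $\delta>0$, there is $s=s(k,\delta)$ such that for every $K$ there are $c,C,\varepsilon_0>0$ with the following property. Suppose that $\varepsilon\le\varepsilon_0$, $T\le c\log(1/\varepsilon)$ and
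$$N_s(U_a)\le K,\qquad D_s(g)\le K\varepsilon^\delta,\quad\text{where } g=(U_0,0)-\mathcal F(U_a).$$
Then (1.1) has a solution on $I$ with $U(0)=U_0$ and
$$N_k(U-U_a)+\varepsilon^{-1}\sup_I\|U-U_a\|_k\le Ce^{CT}\varepsilon^\delta .$$

*Proof.* Increase $\sigma$ so that $\sigma\ge k$; (2.3) and (3.2) remain valid. Let $S_R$, $R\ge1$, be a smooth cutoff to spatial frequencies $\lesssim R$. It commutes with $\partial_t$ and $\mathcal L$, and it is bounded in all our norms. For $j\le n$,
$$N_n(S_Rw)\lesssim R^{n-j}N_j(w),\qquad N_j((1-S_R)w)\lesssim R^{j-n}N_n(w).$$
Put
$$\mu=4\sigma+4,\qquad r=10\mu,\qquad \lambda=\varepsilon^{-6},\qquad R_0=\varepsilon^{-6-\delta},\qquad R=\varepsilon^{-\delta/(2\sigma)}.$$
Choose $\ell\ge r+\sigma$, depending only on $\sigma$ and $\delta$, so that $\lambda R^{2\sigma-\ell}\le\frac12R_0^{-4\mu}$ for small $\varepsilon$. Let $s=\ell+\sigma$. For small $c$ and $\varepsilon_0$, all the constants in (2.3) and (3.2) that occur below are at most $\lambda$.

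**Stage 1: many small steps.** Let $L$ be an integer with $\lambda/L\le\frac12R_0^{-4\mu}$. Define
$$Y_0=U_a,\qquad w_j=\Psi(Y_j)g,\qquad Y_{j+1}=Y_j+L^{-1}S_Rw_j\quad(0\le j<L).$$
As long as $N_s(Y_j)\le K+1$, (3.2) gives
$$N_\ell(w_j)+\varepsilon^{-1}\sup_I\|w_j\|_\ell\le Ce^{CT}\varepsilon^\delta .$$
Hence $N_s(S_Rw_j)\le Ce^{CT}\varepsilon^{\delta/2}\le1$ for small $c$, and the bound $N_s(Y_j)\le K+1$ propagates. In particular $Y_L-U_a$ obeys the estimate claimed in the theorem.

By (2.3),
$$D_\sigma\big(\mathcal F(Y_{j+1})-\mathcal F(Y_j)-L^{-1}g\big)\le\lambda\big(L^{-1}R^{2\sigma-\ell}+L^{-2}\big).$$
Summing over $j$ gives $D_\sigma((U_0,0)-\mathcal F(Y_L))\le R_0^{-4\mu}$.

**Stage 2: Nash–Moser iteration.** Let $U^0=Y_L$, $R_{j+1}=R_j^{3/2}$, and
$$g^j=(U_0,0)-\mathcal F(U^j),\qquad w^j=\Psi(U^j)g^j,\qquad U^{j+1}=U^j+S_{R_j}w^j .$$
Put $e_j=D_\sigma(g^j)$ and $h_j=1+N_{r+2\sigma}(U^j)$. We show by induction that
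$$e_j\le R_j^{-4\mu},\qquad h_j\le R_j^{2\mu},\qquad N_{2\sigma}(U^j)\le K+2 .$$
This holds for $j=0$. If it holds up to $j$, then (2.3) gives $D_{r+\sigma}(g^j)\le\lambda h_j$. By (3.2), $N_0(w^j)\le\lambda e_j$ and $N_r(w^j)\le\lambda^2h_j$.

The new residual $g^{j+1}$ is $d\mathcal F(U^j)(1-S_{R_j})w^j$ minus the quadratic Taylor remainder. Since $R_j\ge\lambda$,
$$e_{j+1}\le R_j^\mu\big(R_j^{-r}h_j+e_j^2\big)\le2R_j^{-7\mu}\le R_{j+1}^{-4\mu},$$
$$h_{j+1}\le R_j^\mu h_j\le R_{j+1}^{2\mu},\qquad N_{2\sigma}(U^{j+1}-U^j)\le R_j^\mu e_j\le R_j^{-3\mu}.$$
This closes the induction. The limit $U$ satisfies $\mathcal F(U)=(U_0,0)$ and $N_{2\sigma}(U-U^0)\le2R_0^{-3\mu}\le\varepsilon^{4+\delta}$. Now use (2.1). $\square$

**Uniqueness.** Return to the absolute value of $\sigma$ and let $k_0=8\sigma+1$. Suppose $U,U'\in C(I;C_b^{k_0})$ are solutions with the same data and $N_\sigma(U)\le K$. Then $w=U'-U$ solves the linearized equation with zero data and a source quadratic in $w$.

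Let $y(t)=\sup_{[0,t]}|w|_0$. While $y$ is small, (3.1) and interpolation give
$$y(t)\le C'\sup_{[0,t]}|w|_{2\sigma}^2\le C''y(t)^{3/2},$$
with constants depending on $\varepsilon$ and on the two solutions. Since $y$ is continuous and $y(0)=0$, it vanishes identically.

## 5. Approximate solutions with bounded envelope

We write the construction for $A$ with all derivatives bounded. It has finitely many steps and each uses finitely many derivatives. It therefore requires only $\sup_\tau|A|_m\le K$ for a finite $m$.

Let $\mathcal S$ be the class of functions $f(X,\tau)$, possibly depending on $\varepsilon$, such that
$$|\partial_X^i\partial_\tau^jf|\le C_{ij}e^{C_{ij}T}\quad\text{on }\mathbb R\times[0,T].$$
This is an algebra, stable under $\partial_X$, $\partial_\tau$ and $\Lambda_X=|\partial_X|$. A *profile* is a real finite sum $\sum_nf_ne^{in\theta}$ with $f_n\in\mathcal S$. From now on, $O(\varepsilon^j)$ means bounded by $Ce^{CT}\varepsilon^j$ together with as many derivatives as are needed.

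On the harmonic $fe^{in\theta}$ we have
$$\partial_x=in+\varepsilon\partial_X,\qquad \partial_t=-in-\tfrac\varepsilon2\partial_X+\varepsilon^2\partial_\tau,$$
$$\Lambda=|n|-i\varepsilon\operatorname{sgn}(n)\partial_X+O(\varepsilon^\infty)\quad(n\ne0),\qquad \Lambda=\varepsilon\Lambda_X\quad(n=0). \tag{5.1}$$
For $n\ne0$ the formula for $\Lambda$ is exact on the $X$-frequencies below $1/(2\varepsilon)$, and the remaining part of $f$ is $O(\varepsilon^\infty)$.

The usual expansion of the mean flow inverts $\Lambda_X$, which is impossible in $\mathcal S$. The next lemma replaces that step.

**Lemma 5.1.** For $f,f',g\in\mathcal S$ there are $\eta(X,\tau)$ and $\psi(X,\tau)$ with
$$\eta_t-\Lambda\psi=\partial_xf+\Lambda f'+O(\varepsilon^\infty),\qquad \psi_t+\eta=g,$$
such that $\eta,\ \partial_X\psi,\ \Lambda_X\psi,\ \varepsilon^2\psi\in\mathcal S$. As a function of $x$, $\psi$ satisfies $\langle\psi\rangle_0\le Ce^{CT}$.

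*Proof.* We solve
$$\psi_{tt}+\Lambda\psi=H:=\varepsilon^2g_\tau-\partial_x(f+g/2)-\Lambda f'$$
and set $\eta=g-\psi_t$. Since $T\ge1/K$, Seeley's theorem [Se] extends $f,f',g$ to $\tau<0$, with bounds of the same form, so that they vanish for $\tau\le-1$. Smoothly discard the $x$-frequencies $|\xi|\ge1$ of $H$, at a cost $O(\varepsilon^\infty)$.

In the frame moving with speed $1/2$, put
$$\psi(t)=\int_{-\varepsilon^{-2}}^te^{(t-t')\partial_x/2}\,\frac{\sin((t-t')\Lambda^{1/2})}{\Lambda^{1/2}}H(t')\,dt' .$$
This solution operator commutes with $\partial_X$ and $\partial_\tau$, so it suffices to prove the undifferentiated bounds.

Decompose into dyadic $x$-frequency blocks $\Delta_\lambda$, $\varepsilon^4\le\lambda\lesssim1$, where the lowest block contains all $|\xi|\lesssim\varepsilon^4$. We claim that
$$|\Delta_\lambda\psi|_0\le Ce^{CT}\lambda^{-1}\max_{j\le2}\sup_\tau|\Delta_\lambda\partial_\tau^jH|_0 . \tag{5.2}$$
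On the lowest block $\Lambda$ has norm $\lesssim\varepsilon^4$ on $L^\infty$, and (5.2) follows from the power series of the sine.

On the other blocks the phases $\omega_\pm=\xi/2\pm|\xi|^{1/2}$ have size $\lambda^{1/2}$. The multiplier $e^{it\omega_\pm}$, restricted to the block, has a kernel of $L^1$ norm $\lesssim1+|t|\lambda^{1/2}$. Integrate by parts twice in $t'$. Apart from the factor $\Lambda^{-1/2}$, the boundary terms have size $\lambda^{-1/2}+\varepsilon^2\lambda^{-1}\lesssim\lambda^{-1/2}$. The remaining integral has size at most
$$\varepsilon^4\lambda^{-1}\cdot(1+T)\varepsilon^{-2}\cdot(1+T)\varepsilon^{-2}\lambda^{1/2}=(1+T)^2\lambda^{-1/2}.$$
This proves (5.2).

The form of $H$ now gives
$$|\Delta_\lambda\psi|_0\le Ce^{CT}(1+\varepsilon^2/\lambda)(1+\lambda/\varepsilon)^{-2}.$$
After multiplication by any of $\varepsilon^2$, $\lambda/\varepsilon$ or $\lambda^{1/2}$, the dyadic sum is at most $Ce^{CT}$. These are the required bounds for $\psi$. Finally, $\eta=g+\frac\varepsilon2\psi_X-\varepsilon^2\psi_\tau\in\mathcal S$. $\square$

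**Lemma 5.2.** Let $v_1,v_2$ be bounded with all derivatives, uniformly in $T$, and let $f\in\mathcal S$. Then
$$iu_\tau-\tfrac18u_{XX}=v_1u+v_2\bar u+f,\qquad u(0)=0,$$
has a solution in $\mathcal S$.

*Proof.* We use modulation spaces, as in [BGOR]. Take $\chi\in C_c^\infty$ with $\sum_{j\in\mathbb Z}\chi(\cdot-j)=1$, and put
$$\|u\|_{\mathcal M^n}=\sum_j(1+|j|)^n|\chi(-i\partial_X-j)u|_0 .$$
Then $|u|_n\lesssim\|u\|_{\mathcal M^n}\lesssim|u|_{n+2}$ and
$$\|uv\|_{\mathcal M^n}\lesssim\|u\|_{\mathcal M^n}\|v\|_{\mathcal M^0}+\|u\|_{\mathcal M^0}\|v\|_{\mathcal M^n}. \tag{5.3}$$
By Galilean invariance, the Schrödinger group has the same $L^\infty$ bound on every block. Its norm on $\mathcal M^n$ is therefore at most $Ce^{C|\tau|}$. Duhamel's formula and Gronwall's inequality give the solution and bound its $X$-derivatives. The equation bounds its $\tau$-derivatives. $\square$

**Proposition 5.3.** Given $s$, there is $m$ such that, under the hypotheses of Theorem 1 with $c$ and $\varepsilon_0$ small, there is $U_a=\sum_{p=1}^{11}\varepsilon^pU_p$ with
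$$U_1=(\operatorname{Re},\operatorname{Im})(Ae^{i\theta}),\qquad N_s(U_a)\le C(s,K),\qquad \partial_tU_a-\mathcal LU_a-\mathcal N(U_a)=O(\varepsilon^{12}).$$
Each $U_p$ is a pair of profiles, except that the zero harmonic of its second component satisfies only the bounds of Lemma 5.1.

*Proof.* **Expansion of the nonlinearity.** By Lemma 2.2(2) and induction, each Taylor coefficient of $\mathcal N$ is built from $\eta,\psi_x,\Lambda\psi$ by products and applications of $\partial_x$ and $\Lambda$. Its first component has the form $\partial_x(\cdots)+\Lambda(\cdots)$. The first two coefficients (compare [CrS]) are
$$\mathcal N_2=\Big(-(\eta\psi_x)_x-\Lambda(\eta\Lambda\psi),\ \ \tfrac12(\Lambda\psi)^2-\tfrac12\psi_x^2\Big),$$
$$\mathcal N_3=\Big(\Lambda(\eta\Lambda(\eta\Lambda\psi))+\tfrac12(\eta^2\Lambda\psi)_{xx}+\tfrac12\Lambda(\eta^2\psi_{xx}),\ \ -\Lambda\psi\,\big(\eta\psi_{xx}+\Lambda(\eta\Lambda\psi)\big)\Big).$$

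Use (5.1) to expand $\mathcal N(\sum\varepsilon^pU_p)=(\mathcal R,\mathcal R')=\sum_{p\ge2}\varepsilon^p(\mathcal R_p,\mathcal R_p')$ in explicit powers of $\varepsilon$. A second subscript will denote the harmonic. In the zero harmonic of $\mathcal R$ we leave the outer derivative unexpanded, so that $\mathcal R_{p,0}=\partial_xf_p+\Lambda f_p'$ with $f_p,f'_p\in\mathcal S$. All coefficients of order $p$ depend only on $U_1,\dots,U_{p-1}$.

**The harmonic $n=0$.** Define $U_{p,0}$ by Lemma 5.1, with data $f_p,f_p',\mathcal R'_{p,0}$.

**The harmonics $n\ge1$.** Negative harmonics are defined by conjugation. The system is equivalent to
$$\eta=\mathcal R'-\psi_t,\qquad(\partial_t^2+\Lambda)\psi=\partial_t\mathcal R'-\mathcal R, \tag{5.4}$$
which we impose order by order. The first equation determines $\eta_{p,n}$ from $\psi_{p,n}$ and lower orders. In the second,
$$\partial_t^2+\Lambda=(n-n^2)+i\varepsilon(n-1)\partial_X+\varepsilon^2\big(\tfrac14\partial_X^2-2in\partial_\tau\big)-\varepsilon^3\partial_X\partial_\tau+\varepsilon^4\partial_\tau^2 .$$
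For $n\ge2$, order $p$ therefore determines $\psi_{p,n}$ from lower orders. In particular, the harmonics $\pm2$ of $U_2$ are $\frac12(\operatorname{Re},\operatorname{Im})(A^2e^{2i\theta})$.

For $n=1$, put $A_p=2i\psi_{p,1}$. It is governed by order $p+2$. Two observations simplify that equation:

- When $\partial_x,\Lambda$ are replaced by their leading terms $in,|n|$, zero harmonics of the arguments do not contribute to $\mathcal N_2$.
- A quadratic interaction of $U_1$ with an odd harmonic produces only even harmonics.

For $p=1$ the right side of (5.4) is consequently pointwise in $A$, and by shifting $\theta$ we may compute it for real $A$. The interaction of $U_1$ with $U_2$ in $\mathcal N_2$ has first harmonic $(\frac12A^3\sin\theta,0)$. The first harmonic of $\mathcal N_3(U_1)$ is $(\frac14A^3\sin\theta,-\frac14A^3\cos\theta)$. So the right side is $-A^3\sin\theta$, and the equation is
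$$\tfrac14A_{XX}-2iA_\tau=-|A|^2A.$$
This is (1.2).

For $p\ge2$, the two observations show that $U_{p+1}$ enters only through its second harmonic and that no derivative of $A_p$ occurs on the right. The unknown $A_p$ occurs in three places:

- in $U_{p+1,2}$, through a multiple of $AA_p$;
- in the interaction of $U_{2,2}$ with $U_{p,-1}$;
- in the cubic interaction of $U_1,U_1,U_p$.

The equation thus has the form
$$i\partial_\tau A_p-\tfrac18\partial_X^2A_p=c_1|A|^2A_p+c_2A^2\bar A_p+r_p,$$
with constants $c_1,c_2$, and with $r_p\in\mathcal S$ determined by $U_1,\dots,U_{p-1}$. Lemma 5.2 solves it. This completes the induction.

**The estimates.** Truncate at $p=11$. Then $|U_a|_n+|\partial_tU_a|_n\le C\varepsilon+Ce^{CT}\varepsilon^2\lesssim\varepsilon$ for small $c$. By (2.2), the remainder after the Taylor polynomial of $\mathcal N$ of degree $11$ is $O(\varepsilon^{12})$. All explicit orders up to $11$ cancel by construction, so the residual is $O(\varepsilon^{12})$. The bound on $N_s(U_a)$ follows from $\partial_tU_a-\mathcal LU_a=\mathcal N(U_a)+O(\varepsilon^{12})$. $\square$

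## 6. Proofs of the main results

**Theorem 1(a) and (c).** Fix $k'\ge k_0$ exceeding $k$ by a sufficiently large absolute constant. Let $s=\max(s(k',4),s(k',\delta))$ and take $U_a$ from Proposition 5.3. There is no circularity, because $s$ in Theorem 4.1 does not depend on $K$.

With $U_0=U_a(0)$, (2.1) gives $D_s(g)\le Ce^{CT}\varepsilon^5\le\varepsilon^4$. Theorem 4.1 yields a solution $U$ with
$$|U-U_a|_{k'}+|\partial_t(U-U_a)|_{k'}+\|U-U_a\|_{k'}\le Ce^{CT}\varepsilon^5. \tag{6.1}$$
Together with (2.2), this proves (a). For (c), apply Theorem 4.1 to the same $U_a$, with data $U_0'$ and exponent $\delta$, and combine the result with (6.1). Uniqueness was proved in Section 4.

**Theorem 1(b).** By (6.1) and $V=\psi_x-B\eta_x$,
$$V=\varepsilon v_1+\varepsilon^2v_2+\varepsilon^3v_3+O(\varepsilon^4),$$
with profiles $v_p$. Here $v_1=\operatorname{Re}(Ae^{i\theta})$ and $v_{2,0}=\frac12|A|^2$.

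Let $\mathbf D=\partial_t+V\partial_x$. We choose a profile $\Xi=\sum_{p=1}^3\varepsilon^p\Xi_p$ without zero harmonic, and $\bar V=\varepsilon^2\bar v_2+\varepsilon^3\bar v_3$ with $\bar v_p\in\mathcal S$, such that
$$\mathbf D(x-\Xi)=\bar V+O(\varepsilon^4). \tag{6.2}$$
At order $p$, this asks that $\bar v_p-\partial_\theta\Xi_p$ equal a known profile. Take $\bar v_p$ to be its mean in $\theta$ and integrate the rest. One finds
$$\Xi_1=-\operatorname{Im}(Ae^{i\theta}),\qquad \bar v_2=(v_2+v_1^2)_0=|A|^2 .$$

Let $x(\alpha,t)$ solve $x_t=V(x,t)$, with labels chosen so that $x-\Xi(x,0)=\alpha$ at $t=0$. Put $z=x+i\eta(x,t)$ and $\gamma=x-\Xi(x,t)$. Below, all Eulerian functions are evaluated at $(x(\alpha,t),t)$.

By (6.2), $\gamma_t=\bar V+O(\varepsilon^4)$. Also $\gamma_\alpha=(1-\Xi_x)x_\alpha$ and $\bar V_x=O(\varepsilon^3)$. Hence
$$\partial_t\log\gamma_\alpha=\frac{\bar V_x+O(\varepsilon^4)}{1-\Xi_x}=\bar V_x+O(\varepsilon^4)=-2\mathbf D\bar V+O(\varepsilon^4).$$
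The last equality holds because $\bar V$ is a function of $(X,\tau)$ of size $\varepsilon^2$. Integrating along the trajectory gives
$$\log\gamma_\alpha=-2\big[\bar V\big]_0^t+\int_0^tO(\varepsilon^4)\,dt'=O(\varepsilon^2).$$
The $j$-th $\alpha$-derivative of the right side involves only $\partial_\alpha x,\dots,\partial_\alpha^jx$. By induction on $j$ we obtain, in $C_b^k$,
$$x_\alpha=\frac{\gamma_\alpha}{1-\Xi_x}=1-\varepsilon\operatorname{Re}(Ae^{i\theta})+O(\varepsilon^2).$$
Therefore
$$z_\alpha=x_\alpha(1+i\eta_x)=1-\varepsilon Ae^{i\theta}+O(\varepsilon^2),$$
$$z_t=V+iB=\varepsilon Ae^{i\theta}+O(\varepsilon^2),\qquad z_{tt}=\mathbf D(V+iB)=-i\varepsilon Ae^{i\theta}+O(\varepsilon^2).$$

It remains to express these in terms of $\alpha$. Integrating $\gamma_t$ gives $x-\alpha=O(1)$. Along the trajectory, then,
$$\bar V=\varepsilon^2|A(\varepsilon(\alpha-t/2),\varepsilon^2t)|^2+O(\varepsilon^3).$$
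Integrating again gives $x=\alpha+\Theta+O(\varepsilon)$. This holds in $C_b^k$, since $x_\alpha-1$ and $\Theta_\alpha$ are $O(\varepsilon)$. Hence $Ae^{i\theta}=W+O(\varepsilon)$ along trajectories, which proves (b). $\square$

**Corollary 2.** All derivatives of $A_P$ are bounded on $\mathbb R^2$, and the hypotheses of Theorem 1 are invariant under translations and phase rotations. Apply the theorem on an interval of slow length $T=2c'\log(1/\varepsilon)$ centred at $\tau=0$. Choose $c'\le c/2$ so small that $Ce^{CT}\le\varepsilon^{-1/2}$. Finally, $|A_P(\cdot,0)|\le A_P(0,0)=3$, and $|A_P|\to1$ uniformly in $X$ as $|\tau|\to\infty$. $\square$

**Corollary 3.** The solution $A$ is bounded in $\mathcal M^0$. Approximate $A(0)$ in $\mathcal M^0$ by band-limited data. By (5.3) and Gronwall's inequality, the corresponding solutions $A^{(j)}$ exist on $[0,T]$ for large $j$ and converge uniformly to $A$. For the same reason each of them is bounded in every $\mathcal M^n$. Apply Theorem 1 to $A^{(j)}$ and let $j\to\infty$ sufficiently slowly as $\varepsilon\to0$. $\square$

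## References

- [ABZ] T. Alazard, N. Burq, C. Zuily, *Cauchy theory for the gravity water waves system with non-localized initial data*, Ann. Inst. H. Poincaré C 33 (2016).
- [BGOR] Á. Bényi, K. Gröchenig, K. Okoudjou, L. Rogers, *Unimodular Fourier multipliers for modulation spaces*, J. Funct. Anal. 246 (2007).
- [CS] G. Chen, Q. Su, *Nonlinear modulational instability of the Stokes waves in 2D full water waves*, Comm. Math. Phys. (2023); arXiv:2012.15071.
- [Cr] D. Creamer, F. Henyey, R. Schult, J. Wright, *Improved linear representation of ocean surface waves*, J. Fluid Mech. 205 (1989).
- [CrS] W. Craig, C. Sulem, *Numerical simulation of gravity waves*, J. Comput. Phys. 108 (1993).
- [D] W.-P. Düll, *Validity of the nonlinear Schrödinger approximation for the two-dimensional water wave problem with and without surface tension in the arc length formulation*, Arch. Ration. Mech. Anal. (2021); arXiv:1907.03014.
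- [DSW] W.-P. Düll, G. Schneider, C. E. Wayne, *Justification of the nonlinear Schrödinger equation for the evolution of gravity driven 2D surface water waves in a canal of finite depth*, Arch. Ration. Mech. Anal. 220 (2016).
- [H] R. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).
- [HIT] J. Hunter, M. Ifrim, D. Tataru, *Two dimensional water waves in holomorphic coordinates*, Comm. Math. Phys. 346 (2016).
- [IT] M. Ifrim, D. Tataru, *The NLS approximation for two dimensional deep gravity waves*, Sci. China Math. 62 (2019).
- [IWZ] M. Ifrim, J. Wilkening, X. Zhao, *Local well-posedness of spatially quasiperiodic gravity water waves in two dimensions*, arXiv:2603.23908.
- [L] D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).
- [Se] R. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).
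- [ST1] G. Schneider, N. Thorin, *Approximate Peregrine solitons in dispersive nonlinear wave equations*, Water Waves 7 (2025).
- [ST2] G. Schneider, N. Thorin, *About the occurrence of Akhmediev breathers in dispersive systems*, arXiv:2611.24514.
- [Su] Q. Su, *Justification of Peregrine soliton from full water waves*, arXiv:1901.04083.
- [TW] N. Totz, S. Wu, *A rigorous justification of the modulation approximation to the 2D full water wave problem*, Comm. Math. Phys. 310 (2012).
- [W] S. Wu, *Almost global wellposedness of the 2-D full water wave problem*, Invent. Math. 177 (2009).
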